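\documentclass[10pt,a4paper,reqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{propx}[thmx]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gt}{\mathrm G_2}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ob}{\mathfrak o}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\pr}{\mathrm{pr}}
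\newcommand{\pt}{\partial}

\begin{document}

\title{\textbf{Singularities of the Laplacian flow in every isotopy class}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Bryant's Laplacian flow develops finite-time singularities on every compact $7$-manifold on which it is defined, and in every isotopy class: any closed $\Gt$-structure can be deformed, through cohomologous closed $\Gt$-structures, to one whose flow blows up in finite time. This applies to flat tori and to all compact manifolds with holonomy $\Gt$. Hence no hypothesis on the manifold or on the class can guarantee long-time existence.

In the first part we show that an exact deformation inside an arbitrary ball creates an arbitrarily large piece of the product of $\R^3$ with the Eguchi--Hanson space. In the second part we construct solutions along which the periods of the Eguchi--Hanson fibres follow the gradient of a caloric polynomial, so that one fibre collapses. The singularities have Type~II, with curvature of order $(T-t)^{-m}$ for any prescribed integer $m\geqslant2$.
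\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

To use a flow of geometric structures, one wants to read off from the initial data whether it survives. For the K\"ahler--Ricci flow the answer is cohomological. The existence time depends only on the K\"ahler class \cite{TZ}, and on a Calabi--Yau manifold every K\"ahler metric flows to a Ricci-flat one \cite{Cao}. Fadel, Loubeau, Moreno and S\'a Earp \cite{FLMS} built a common framework for flows of $H$-structures, continued in \cite{FFLMS}, and studied the corresponding question for the harmonic flow, which fixes the metric. They prove convergence for small data, and they obtain singularities in homotopy classes that contain no torsion-free structure.

To find metrics of special holonomy one has to let the metric move. For $H=\Gt$ the principal candidate is Bryant's \emph{Laplacian flow} \cite{Bry} of closed positive $3$-forms,
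\begin{equation}\label{LF}\tag{LF}
\pt_t\varphi=\Delta_\varphi\varphi,\qquad d\varphi=0 .
\end{equation}
It preserves the cohomology class, and its stationary points on a compact manifold are the torsion-free $\Gt$-structures. Call two closed $\Gt$-structures \emph{isotopic} if they are joined by a smooth path of cohomologous closed $\Gt$-structures. The basic question is to find the isotopy classes in which \eqref{LF} exists for all time. The class of a torsion-free structure is the obvious candidate.

Bryant--Xu \cite{BX} proved short-time existence and uniqueness, and Lotay--Wei \cite{LW1} gave extension criteria. Torsion-free structures are dynamically stable \cite{LW2}; see \cite{LL} for $C^0$-stability. Convergence for large data is known under a K\"ahler ansatz \cite{PS} and with large torus symmetry \cite{FHY}. In the other direction, there are shrinking solitons on noncompact manifolds, due to Lauret \cite{Lau} and Haskins--Nordstr\"om \cite{HN} among others. Singularities on compact manifolds have been expected \cite[\S1.1]{HN}, but to our knowledge no example has appeared in the literature; cf.\ \cite[\S2.4]{FY2}. We show that they occur in all isotopy classes. Write $\tau=d^*\varphi$ for the torsion.

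\begin{thmx}[Theorem \ref{thm:main}]\label{thmA}
Let $\bar\varphi$ be a closed $\Gt$-structure on a compact $7$-manifold $M$, and let $m\geqslant2$ be an integer. Then $\bar\varphi$ is isotopic to a closed $\Gt$-structure whose Laplacian flow has finite maximal time $T$. Along this flow the volume is bounded and, as $t\to T$,
\[
C^{-1}(T-t)^{-m}\leqslant\sup_M|\Rm|\leqslant C(T-t)^{-m},\qquad \sup_M|\tau|^2\leqslant C(T-t)^{-1}.
\]
Rescaled at the curvature scale about suitable points, the time slices converge to the product of $\R^3$ with the Eguchi--Hanson space.
\end{thmx}

\begin{corx}
Every torsion-free $\Gt$-structure on a compact manifold, including the flat one on $\mathbb T^7$, is isotopic to a closed $\Gt$-structure whose Laplacian flow becomes singular in finite time.
\end{corx}

Thus the analogue of Cao's theorem fails on every compact $\Gt$-manifold. The closest statement for another flow is the theorem of Neves \cite{Nev} on singularities of Lagrangian mean curvature flow in every Hamiltonian isotopy class, although the methods are unrelated.

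\bigskip

A result valid on every manifold needs a mechanism that fits in a ball. Section \ref{sec:geom} provides it. Let $X\cong T^*\mathbb S^2$ be the Eguchi--Hanson space.

\begin{propx}[Proposition \ref{prop:plant}]
Any closed $\Gt$-structure is isotopic, by a deformation supported in a given ball, to one which contains, up to scale, any prescribed compact subset of the torsion-free product $\R^3\times X$.
\end{propx}

Inside this region we let the fibres vary over $\R^3$. Their periods on the $2$-sphere form a closed $1$-form $df$, and the fibre over $x$ has size $|df(x)|^{1/2}$. Such families were introduced by Joyce--Karigiannis \cite{JK}, with $df$ harmonic, to construct torsion-free structures; see \cite{MM} for the closed case. Along the flow $f$ should solve the heat equation to leading order, in line with Donaldson's adiabatic picture \cite{Don}. In several variables the heat equation can create critical points \cite{Dam}, and a critical point of $f$ is a collapsed fibre. By contrast, Fine--Yao \cite{FY1} exclude such bubbles for hypersymplectic flows with bounded torsion, where the periods are constant.

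Section \ref{sec:flow} turns this picture into a proof. We take for $f$ a caloric polynomial of degree $2m+1$ whose first critical point appears at $(x,t)=(0,0)$. The fibres then shrink much faster than the parabolic scale. We derive the heat equation for the periods from the identity $d\psi=\tau\wedge\varphi$ (Proposition \ref{prop:period}), and use it to solve \eqref{LF} to any order at the singular point (Theorem \ref{thm:approx}). An energy estimate and a smoothing argument reduce the exact linearised equation to this formal construction (Proposition \ref{prop:linear}), and a contraction argument finishes the proof.

Obtaining Type~II singularities from higher eigenfunctions is an idea of Vel\'azquez \cite{Vel}, used for the Ricci flow by Stolarski \cite{Sto}. Ricci flows with Eguchi--Hanson bubbles appear in \cite{App,BK,DO}. Our initial data are finely tuned, and we make no claim about generic data.

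\bigskip
\noindent\textbf{Notation and Conventions.}
Compact manifolds have no boundary. Repeated indices are summed from $1$ to $3$. The letter $C$ denotes a constant that may change from line to line, and $A\asymp B$ means $C^{-1}B\leqslant A\leqslant CB$. The symbol $\circledast$ denotes a universal bilinear expression. Hodge Laplacians $\Delta$ are nonnegative, and $\Box=\pt_t-\sum\pt_j^2$ is the Euclidean heat operator. We write $D$ for linearisation. We fix a smooth nonincreasing function $\vartheta$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{Eguchi--Hanson spaces in closed $\Gt$-manifolds}\label{sec:geom}

\subsection{Infinitesimal deformations and torsion}

Let $\varphi$ be a closed $\Gt$-structure and $\psi=*\varphi$. We recall from \cite{Bry} the decompositions $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$, where $\Lambda^2_7=\{\iota_V\varphi\}$, and the identities
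\begin{equation}\label{eq:basic}
*(\beta\wedge\varphi)=2\pi_7\beta-\pi_{14}\beta,\qquad \tau\in\Omega^2_{14},\qquad d\psi=\tau\wedge\varphi .
\end{equation}
For a path of closed $\Gt$-structures and a time-dependent vector field $V$, set
\[
\cF(\varphi,V):=\pt_t\varphi-d\tau(\varphi)-d(\iota_V\varphi).
\]
On a compact manifold, a smooth solution of $\cF=0$ becomes a solution of \eqref{LF}, with the same initial value, after pulling back by the flow of $-V$. The next lemma is the computation behind the gauge fixing of \cite{BX}.

\begin{lemma}\label{lem:Dtau}
For every $3$-form $\chi$,
\[
D\tau(\chi)=-d^*\chi+2\,dY(\chi)-\iota_{W(\chi)}\varphi+\tau\circledast\chi ,
\]
where the $1$-form $Y(\chi)$ is algebraic in $\chi$ and the vector field $W(\chi)$ is of first order in $\chi$.
\end{lemma}

\begin{proof}
We have $\tau=-*d\psi$ and $D\psi(\chi)=*(\frac43\pi_1\chi+\pi_7\chi-\pi_{27}\chi)$ \cite{Bry}. Write $\pi_1\chi=u\varphi$ and $\pi_7\chi=*(Y\wedge\varphi)$. Then
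\[
D\tau(\chi)=-d^*\chi+\tfrac73d^*(u\varphi)+2d^*\pi_7\chi+\tau\circledast\chi .
\]
Finally $d^*(u\varphi)=-\iota_{\nabla u}\varphi+u\tau$, and $d^*\pi_7\chi=-*(dY\wedge\varphi)=dY-3\pi_7dY$ by \eqref{eq:basic}.
\end{proof}

If $(\omega_i)$ is a hyperk\"ahler triple on a $4$-manifold with volume form $\mathrm{vol}_4$, its product with $\R^3$ carries the torsion-free structure
\begin{equation}\label{eq:product}
\varphi=dx^{123}-dx^i\wedge\omega_i,\qquad \psi=\mathrm{vol}_4-(*_3dx^i)\wedge\omega_i .
\end{equation}

\subsection{The Eguchi--Hanson space}

Write the flat hyperk\"ahler triple on $\R^4$ as $d\alpha_i$, where $\alpha_i=|y|^2\eta_i$ and $(\eta_i)$ is an invariant coframe on $\mathbb S^3$. For $\lambda\in\R^3\setminus\{0\}$ define $1$-forms on $(\R^4\setminus\{0\})/\pm1$ by
\[
\beta_i^\lambda=\big[(|y|^4I+\lambda\lambda^t)^{1/2}\big]_{ij}\eta_j\quad(i=1,2,3),\qquad
\beta_0^\lambda=(|y|^4+|\lambda|^2)^{-1/2}\lambda_j\eta_j .
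\]
For radial functions $A,B$, the form $d(A\eta_i)\wedge d(B\eta_j)$ is a fixed nonzero multiple of $\delta_{ij}\,d(AB)\wedge\eta_{123}$. Hence $(d\beta_i^\lambda)$ is a hyperk\"ahler triple and $d\beta^\lambda_0$ is anti-self-dual.

The group $\mathsf G=\R_+\times\mathrm{Sp}(1)$ of similarities that rescale and rotate the flat triple acts on $\R^3$ through $q^*\alpha=q\cdot\alpha$. Denoting by $|q|$ the dilation factor, we have
\begin{equation}\label{eq:equiv}
|q\cdot\lambda|=|q|^2|\lambda|,\qquad q^*\beta^{q\cdot\lambda}=q\cdot\beta^\lambda,\qquad q^*\beta_0^{q\cdot\lambda}=\beta_0^\lambda ,
\end{equation}
where $\beta=(\beta_1,\beta_2,\beta_3)$.

For $\lambda=e_1$ the metric completion is the Eguchi--Hanson space $X$, obtained by inserting a $2$-sphere at the origin. On $X$ we call the coordinate $z$ instead of $y$. The forms $|z|^4$, $|z|^4\eta_1$, $|z|^2\eta_2$, $|z|^2\eta_3$ and $d\eta_1$ are smooth on $X$. Put
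\[
\nu_c:=d\big(\vartheta(2|z|)\eta_1\big),\qquad c_0:=\int_X\nu_c\wedge\nu_c\neq0 .
\]
The $2$-form $\nu_c$ is smooth, closed and supported in $\{|z|\leqslant1\}$.

\begin{lemma}\label{lem:family}
For $\zeta\in\R^3$ near $e_1$ there are smooth $1$-forms $b_0^\zeta,\dots,b_3^\zeta$ on $X$, depending smoothly on $\zeta$ and equal to $\beta_0^\zeta,\dots,\beta_3^\zeta$ on $\{|z|\geqslant2\}$, such that
\[
\omega_i^\zeta:=\zeta_i\nu_c+db_i^\zeta
\]
is a hyperk\"ahler triple for which $\nu^\zeta:=\nu_c+db_0^\zeta$ is anti-self-dual.
\end{lemma}

\begin{proof}
Choose $q_\zeta\in\mathsf G$ with $q_\zeta\cdot e_1=\zeta$, and diffeomorphisms $G_\zeta$ of $(\R^4\setminus\{0\})/\pm1$ equal to $q_\zeta$ on $\{|z|\leqslant1\}$ and to the identity on $\{|z|\geqslant2\}$. Both can be taken smooth in $\zeta$ and trivial at $e_1$. Set
\[
b_i^\zeta=G_\zeta^*\beta_i^\zeta-\zeta_i\vartheta(2|z|)\eta_1,\qquad b_0^\zeta=G_\zeta^*\beta_0^\zeta-\vartheta(2|z|)\eta_1 .
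\]
These are smooth on $X$ by \eqref{eq:equiv}.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $2<p<4$, and let $G$ be a differential form on $X$ of order $O(|z|^{-p})$, with the corresponding decay of all derivatives. If $\int_XG\wedge\nu^\zeta=0$, then the equation $\Delta u=G$, for the metric of $\omega^\zeta$, has a unique decaying solution whose integral over the $2$-sphere vanishes. It is $O(|z|^{2-p})$ with all derivatives. The solution operator is continuous and depends smoothly on $\zeta$.
\end{lemma}

\begin{proof}
The interval $(-2,0)$ contains no indicial root. So, by \cite{LM}, $\Delta$ is Fredholm between the corresponding weighted spaces, and its kernel and cokernel both consist of the harmonic forms of order $O(|z|^{-2})$. Integration by parts shows that these are closed and coclosed. This forces the coefficient of $|z|^{-2}$ to vanish, so they lie in $L^2$. The $L^2$ harmonic forms on $X$ are the multiples of $\nu^\zeta$ \cite{Loc}, and $\nu^\zeta$ has nonzero integral over the sphere.
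\end{proof}

\subsection{Creating a product region}

\begin{proposition}\label{prop:plant}
Let $\bar\varphi$ be a closed $\Gt$-structure on $M$, let $U\subset M$ be nonempty and open, and let $K\subset\R^3\times X$ be compact. Then there is a path of closed $\Gt$-structures $\bar\varphi+d\sigma_s$, with $\sigma_0=0$ and $\sigma_s$ compactly supported in $U$, whose endpoint restricts on an embedded copy of $K$ to a constant multiple of \eqref{eq:product}.
\end{proposition}

\begin{proof}
In suitable coordinates about a point of $U$, the difference between $\bar\varphi$ and the standard constant form has a primitive vanishing to second order. Cutting this primitive off at a small scale is a $C^0$-small exact deformation, after which $\bar\varphi$ is flat on a small ball. By scaling, it therefore suffices to deform with compact support the flat structure
\[
d\theta\wedge\omega_0+\operatorname{Re}\Omega\quad\text{on }\R\times\C^3,\qquad \omega_0=dd^c|v|^2,\quad \Omega=dv_1\wedge dv_2\wedge dv_3 .
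\]

Let $s=v_1^2+v_2^2+v_3^2$, and let $Q=\{s=1\}$ carry the residue form $\Omega_Q$. There is a strictly plurisubharmonic function $p_Q$ on $Q$ such that $dd^cp_Q$, $\operatorname{Re}\Omega_Q$ and $\operatorname{Im}\Omega_Q$ form an Eguchi--Hanson triple \cite{Ste}. Over the disc $|s-s_0|<s_0/2$, with $s_0>0$, the map
\[
v\longmapsto\big(u,\,s^{-1/2}v\big),\qquad u=\tfrac23s^{3/2},
\]
is an open holomorphic embedding into $\C\times Q$, and it takes $\Omega$ to $du\wedge\Omega_Q$. With $p=|u|^2+p_Q$, the form $d\theta\wedge dd^cp+\operatorname{Re}(du\wedge\Omega_Q)$ on $\R\times\C\times Q$ is isomorphic, up to scale, to \eqref{eq:product}. For $s_0$ and $L$ large, the image of
\[
K':=\{|s-s_0|\leqslant s_0/16,\ |v|\leqslant L\}
\]
contains a translate of any given compact subset of $\C\times Q$.

We claim that there is a K\"ahler form $\omega_1=\omega_0+dd^ck$ on $\C^3$, with $k$ compactly supported, which equals $\delta\,dd^cp$ on $K'$ for some $\delta>0$. Put $\vartheta_1=\vartheta(8|s-s_0|/s_0)$ and
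\[
P=\vartheta_1p+(1-\vartheta_1)|v|^2+A\,k_1(s).
\]
Here $k_1$ is subharmonic on $\C$, vanishes for $|s-s_0|\leqslant s_0/16$, and is strictly subharmonic elsewhere. Off the support of $d\vartheta_1$ the function $P$ is strictly plurisubharmonic. On that support its Levi form is positive on $\ker ds$. Hence $P$ is strictly plurisubharmonic on $\{|v|\leqslant2L\}$ for large $A$. Let $k_2$ be a convex function of $|v|^2$ that vanishes for $|v|\leqslant L$ and equals $|v|^2$ minus a constant for $|v|\geqslant2L$. For small $\delta$, the potential $k_2+\delta\,\vartheta(|v|/2L)P$ proves the claim.

The form $d\theta\wedge\omega+\operatorname{Re}\Omega$ is positive for every positive $(1,1)$-form $\omega$. So, for any compactly supported function $e\colon\R\to[0,1]$,
\[
d\theta\wedge\big(\omega_0+e(\theta)\,dd^ck\big)+\operatorname{Re}\Omega
\]
is a closed $\Gt$-structure. It differs from the flat one by $-d(e\,d\theta\wedge d^ck)$. Deform $e$ linearly from $0$ to a function equal to $1$ on a long interval $I$. On $I\times K'$, with $\delta\theta$ as the first coordinate, the endpoint is the product structure.
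\end{proof}

\subsection{A collapsing family}\label{sec:family}

Fix an integer $m\geqslant2$. Homogeneity in $(x,t)\in\R^3\times(-\infty,0]$ is always parabolic, with $t$ of degree $2$. For $-1\leqslant t\leqslant0$, let $\varrho(x,t)\leqslant2$ be a function that is smooth and positive away from $(0,0)$, equal to $(|x|^2-t)^{1/2}$ for $|x|\leqslant1$, and equal to $1$ for $|x|\geqslant2$.

\begin{lemma}\label{lem:F}
There are $t_1<0$, $A>0$, a smooth function $F$ on $\R^3\times[t_1,0]$, and a time-dependent vector field $Z$ on $\R^3$, smooth away from $(0,0)$, such that:
\begin{itemize}
\item[(i)] near $(0,0)$, $F$ is a homogeneous polynomial of degree $2m+1$ with $\Box F=0$, and the components of $Z$ are homogeneous of degree $0$;
\item[(ii)] $F=Ax_1$ and $Z=\pt_1$ for $|x|\geqslant4$;
\item[(iii)] $Zx_1=1$ and $ZF>0$ away from $(0,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The polynomials
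\[
f_1=\sum_{j\geqslant0}\frac{x_2^{2j}}{(2j)!}(\pt_t-\pt_1^2)^j\big(x_1^{2m+1}+x_1(-t)^m\big),\qquad f_2=\operatorname{Re}(x_2+ix_3)^{2m+1}
\]
are caloric and homogeneous of degree $2m+1$. Let
\[
Z=\pt_1+\vartheta(|x|/2)\,(|x|^2-t)^{-m}\,\nabla f_2 .
\]
On the compact set $\{|x|^2-t=1,\ t\leqslant0\}$ we have $Zf_2\geqslant0$, with equality only where $x_2=x_3=0$. At those points $Zf_1=(2m+1)x_1^{2m}+(-t)^m>0$. So, for $C$ large, $f_0=f_1+Cf_2$ satisfies $Zf_0>0$ on that set. By homogeneity, $Zf_0>0$ on $\{|x|\leqslant2,\ t\leqslant0\}$ away from $(0,0)$.

Modify $Z|_{t=0}$ on a ball $|x|\leqslant\delta$ to get a smooth field $Z'$ with $Z'x_1=1$, bounded independently of $\delta$. Let $x_2',x_3'$ be constant along $Z'$ and equal to $x_2,x_3$ on $\{x_1=0\}$. Then $\ell=(x_1^2+x_2'^2+x_3'^2)^{1/2}$ is comparable to $|x|$, uniformly in $\delta$. For small $\delta$ there is thus a nondecreasing function $k\geqslant0$ with $k(\ell)=0$ for $|x|\leqslant\delta$ and $k(\ell)=1$ for $|x|\geqslant1$. At $t=0$ we have $Z(x_1k(\ell))\geqslant k(\ell)$. Hence
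\[
F=\vartheta(|x|)f_0+Ax_1k(\ell)
\]
satisfies (iii) at $t=0$ when $A$ is large. Since $F=f_0$ for $|x|\leqslant\delta$, compactness gives (iii) for all small $t<0$.
\end{proof}

Replace $F$ by $\varepsilon F$, with $\varepsilon>0$ small, and let $\lambda_\infty=\varepsilon Ae_1$. By Proposition \ref{prop:plant}, after an isotopy and a constant rescaling, $(M,\bar\varphi)$ contains the domain $\{|x|\leqslant5,\ |y|\leqslant5\}$ of the product \eqref{eq:product} built from $d\beta^{\lambda_\infty}$. Rescaling only changes the unit of time in \eqref{LF}.

Define $q(x,t)\in\mathsf G$ with $q\cdot e_1=dF$ as follows. Its dilation factor is $|dF|^{1/2}$. Its rotation is the shortest rotation from $e_1$ to the direction of $Z$, followed by the shortest rotation from there to the direction of $dF$. Both angles are acute by (iii), so both rotations lift canonically to $\mathrm{Sp}(1)$. Then $q$ is constant for $|x|\geqslant4$ and homogeneous of degree $m$ near $(0,0)$. In particular
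\begin{equation}\label{eq:small}
|q|\leqslant C\sqrt\varepsilon\,\varrho,\qquad |q^{-1}\pt_xq|\leqslant C\varrho^{-1},
\end{equation}
with $C$ independent of $\varepsilon$.

For $t<0$, let $M_t$ be obtained from $M$ by replacing the product domain with
\[
\{(x,z)\in\R^3\times X:\ |x|\leqslant5,\ |y|\leqslant5\},\qquad y:=q(x,t)z ,
\]
glued in by means of the coordinates $(x,y)$. We call $\{|z|\leqslant4\}$ the \emph{core} and $\{|y|\leqslant2\varrho\}$ the \emph{tube}. By \eqref{eq:small}, the core lies in $\{|y|<\varrho\}$.

A family of $1$-forms on the fibres can be extended to $M_t$ by requiring that it annihilate $\pt_x$ at fixed $z$, or at fixed $y$. We always use the first rule for $|z|\leqslant2$ and the second for $|z|\geqslant4$, and we interpolate with $\vartheta(|z|/2)$. The vector field $\pt_t$ on $\bigcup_tM_t$ is defined by the same interpolation. It preserves $x$, and its flow identifies the manifolds $M_t$ with one another.

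Let $f(x,t)$ be equal to $F$ for $|x|\geqslant4$, with $\zeta:=q^{-1}\cdot df$ close to $e_1$. Give the fibre over $(x,t)$ the hyperk\"ahler triple
\[
\omega=q\cdot\omega^\zeta,\qquad\text{that is,}\qquad \omega_i=(\pt_if)\,\nu_c+d(q\cdot b^\zeta)_i .
\]
On the core put $\beta_i=(q\cdot b^\zeta)_i$. Outside the core put, in the coordinates $(x,y)$,
\[
\beta_i=\alpha_i+\vartheta_2\,(\beta_i^{df}-\alpha_i)+(1-\vartheta_2)\big(1-\vartheta(|(x,y)|)\big)(\beta_i^{\lambda_\infty}-\alpha_i),\qquad \vartheta_2:=\vartheta(|y|/\varrho).
\]
The two definitions fit together by \eqref{eq:equiv}. Set
\begin{equation}\label{eq:ansatz}
\Sigma_f:=-f\nu_c+dx^i\wedge\beta_i,\qquad \varphi_f:=dx^{123}+d\Sigma_f .
\end{equation}
Near the boundary of the domain, $\Sigma_f$ is independent of $t$ and $\varphi_f=\bar\varphi$. So $\varphi_f$ extends to a closed form on $M_t$, and $\pt_t\varphi_f=d\,\pt_t\Sigma_f$ is exact.

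We compare $\varphi_f$ with the fibrewise product $\varphi^\pr:=dx^{123}-dx^i\wedge\omega_i$, formed in the coordinates $(x,z)$ on the core and $(x,y)$ on the rest of the tube. Outside the tube $\varphi^\pr$ denotes the flat form.

\begin{proposition}\label{prop:isotopy}
For small $\varepsilon$, the forms $\varphi_F(t)$, $t\in[t_1,0)$, are closed $\Gt$-structures on $M$ isotopic to $\bar\varphi$.
\end{proposition}

\begin{proof}
The difference $\varphi_F-\varphi^\pr$ comes from $x$-derivatives of $q$ and $dF$, and from the cut-off functions. By \eqref{eq:small} it is $O(\sqrt\varepsilon)$, uniformly in $t$. Hence $\varphi_F(t)$ is a path of cohomologous closed $\Gt$-structures.

At the time $t_1$, join the pair $(\pt_1,\varepsilon Ax_1)$ to $(Z,F)$ by moving linearly first the vector field and then the function. Properties (ii) and (iii) of Lemma \ref{lem:F} persist, and so does \eqref{eq:small}, because $t_1$ is independent of $\varepsilon$. The construction gives a smooth family of manifolds, constant outside the domain, carrying cohomologous closed $\Gt$-structures. Trivialising this family identifies $M_{t_1}$ with $M$. The first structure in the family differs from $\bar\varphi$ by an exact form of size $O(\varepsilon^2)$, and we join the two linearly.
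\end{proof}

From now on $\varepsilon$ is fixed, and constants may depend on it.

\section{The Laplacian flow near the collapsing family}\label{sec:flow}

\subsection{Weights and error estimates}

The \emph{origin} is the ideal point $(x,y,t)=0$ of the space-time $M\times[t_1,0)$. Let $\rho$ be a smooth positive function which, near the origin, is homogeneous of degree $1$ in $(x,y,t)$, is comparable to $\varrho+|y|$, and equals $\varrho$ on the tube. Elsewhere $\rho\asymp1$, with bounded derivatives. Then $|\nabla\rho|\leqslant C$ and $|\pt_t\rho|\leqslant C/\rho$. Define the weights
\[
a:=\rho^m,\qquad r:=|y|+a,\qquad w:=\frac{a^3}{\rho\,r^3},
\]
with $r\asymp1$ away from the origin. On the tube $|q|\asymp a$, on the core $r\asymp a$, and outside the tube $r\asymp\rho$. Since $m\geqslant2$,
\begin{equation}\label{eq:weights}
C^{-1}\rho^{3m-4}\leqslant w\leqslant C\rho^{-1},\qquad rw\leqslant Ca/\rho\leqslant C\rho .
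\end{equation}

We say that a tensor is $\cO(\mu)$, for a weight $\mu$, if it and each of its iterated derivatives of the following kinds is bounded by a constant multiple of $\mu$:
\begin{itemize}
\item on the tube, $\rho\,\pt_x$ and $\rho^2\pt_t$ at fixed $z$, and $r$ times the covariant derivative along the fibres;
\item outside the core, $\rho\,\pt_x$ and $\rho^2\pt_t$ at fixed $y$, and $r\,\pt_y$;
\item away from the origin, all derivatives.
\end{itemize}
The first two conditions agree on their overlap, because $q$ is homogeneous. Each $\cO(\mu)$ is a Fr\'echet space. A spatial derivative costs a factor $r^{-1}$, but $\pt_x$ costs only $\rho^{-1}$, and $\pt_t$ costs $\rho^{-2}$. The geometry is uniformly bounded at scale $r$. In \S\S2.1--2.3 we work near the origin unless we say otherwise.

\begin{definition}
A \emph{state} is a triple $(f,\sigma,\gamma)$, consisting of a function $f(x,t)$, a $2$-form and a $1$-form, with
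\[
f-F=\cO(\rho^{5/4}a^2),\qquad \sigma=\cO(r^2w),\qquad \gamma=\cO(rw).
\]
An \emph{increment of order $\kappa\geqslant0$} is a triple $(h,\sigma',\gamma')$ with
\[
h=\cO(\rho^{\kappa+1}a^2),\qquad \sigma'=\cO(\rho^\kappa r^2w),\qquad \gamma'=\cO(\rho^\kappa rw).
\]
A state determines the closed $\Gt$-structure $\varphi=\varphi_f+d\sigma$, a vector field $V$, and an \emph{error} $E\in\Omega^2_{14}$, through
\begin{equation}\label{eq:E}
E+\iota_V\varphi=\pt_t(\Sigma_f+\sigma)-d\gamma-\tau(\varphi).
\end{equation}
\end{definition}

By construction, $\cF(\varphi,V)=dE$.

\begin{lemma}\label{lem:error}
For every state, $\tau$, $V$ and $E$ are $\cO(w)$. Moreover:
\begin{itemize}
\item[(i)] Their first and second derivatives in the direction of an increment of order $\kappa$ are $\cO(\rho^\kappa w)$ and $\cO(\rho^{2\kappa}w)$, uniformly along segments of states. If $h=0$, the second derivatives are $\cO(\rho^{2\kappa+1}w)$.
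\item[(ii)] The state $(F,0,0)$ has $E=\cO(wa/r)$.
\item[(iii)] If $\sigma'=\cO(\rho^\kappa r^2w)$ and $\gamma'=-2Y(d\sigma')-d^*\sigma'$, then
\[
DE(0,\sigma',\gamma')=\pi_{14}(\pt_t+\Delta_\varphi)\sigma'+\cO(\rho^{\kappa+1}w).
\]
\end{itemize}
\end{lemma}

\begin{proof}
On the core $\beta=\cO(a)$. Outside it, $\beta^\lambda-\alpha$ is obtained by applying to $\alpha$ a smooth matrix function of $\lambda\lambda^t/|y|^4$ that vanishes at $0$, so $\beta-\alpha=\cO(a^4/r^3)$. From \eqref{eq:ansatz} we get
\begin{equation}\label{eq:factors}
\varphi_f-\varphi^\pr=\cO(aw),\qquad \pt_x\varphi^\pr=\cO(wa/r),\qquad \pt_t\Sigma_f=-(\pt_tf)\nu_c+\cO(wa/\rho).
\end{equation}
The term $(\pt_tf)\nu_c$ is $\cO(\rho^{-1})$ and is supported in the core.

Use local coordinates $(x,v)$, where $v=y$ outside the core, and $v$ is a local coordinate on $X$ multiplied by a constant comparable to $a$ on the core. The torsion has the form
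\[
\tau(\varphi)=A_1(\varphi)\,\pt_v\varphi+A_2(\varphi)\,\pt_x\varphi ,
\]
with universal smooth coefficients. Freezing $x$ in $\varphi^\pr$ gives a torsion-free structure, so $A_1(\varphi^\pr)\pt_v\varphi^\pr=0$. With $\chi=\varphi-\varphi^\pr=\cO(rw)$, it follows that
\begin{equation}\label{eq:tau}
\tau=\big(A_1(\varphi^\pr+\chi)-A_1(\varphi^\pr)\big)\pt_v\varphi^\pr+A_1(\varphi)\,\pt_v\chi+A_2(\varphi)\,\pt_x(\varphi^\pr+\chi).
\end{equation}
Since $\pt_v\varphi^\pr=\cO(r^{-1})$, each term is $\cO(w)$, and each is $\cO(wa/r)$ if $\sigma=0$. This proves the first assertion and (ii).

An increment of order $\kappa$ changes $\zeta$ at the rate $\cO(\rho^\kappa)$. Differentiating in its direction therefore multiplies the bounds for $\varphi^\pr$, $\chi$, $\sigma$, $\gamma$ and the quantities in \eqref{eq:factors} by $\rho^\kappa$. Inserting this in \eqref{eq:E} and \eqref{eq:tau} gives the first part of (i). If $h=0$, each second derivative contains an additional factor $d\sigma'=\cO(\rho^\kappa rw)$, and \eqref{eq:weights} gives the second part.

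For (iii), differentiate $E=\pi_{14}\big(\pt_t(\Sigma_f+\sigma)-d\gamma-\tau\big)$ and use Lemma \ref{lem:Dtau}. The variation of $\pi_{14}$ and the term $\tau\circledast d\sigma'$ both contribute $\cO(w\cdot\rho^\kappa rw)$.
\end{proof}

\subsection{Evolution of the periods}

The obstruction in Lemma \ref{lem:fibre} is measured by the closed $2$-form
\[
\hat\nu:=\nu_c+d(\vartheta_2b_0^\zeta)=\cO(a^2/r^4).
\]
It is supported in the tube, and it restricts to $\nu^\zeta$ on the part $|y|\leqslant\varrho$ of each fibre. For a $2$-form $G$ define the function of $(x,t)$
\[
\ob(G):=\int_{\{x\}\times X}G\wedge\hat\nu .
\]
The fibre integral of $r^{-j}$ is at most $Ca^{4-j}$ for $j>4$. In particular, $G=\cO(\rho^\kappa w)$ implies $\ob(G)=\cO(\rho^{\kappa-1}a^2)$.

\begin{proposition}\label{prop:period}
For every state,
\[
\ob(E)=-c_0\,\Box f+\mathcal R,\qquad \mathcal R=\cO(a^2).
\]
The derivative of $\mathcal R$ in the direction of an increment of order $\kappa$ is $\cO(\rho^\kappa a^2)$.
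\end{proposition}

\begin{proof}
Call a term negligible if it is $\cO\big((r/\rho)\cdot w\cdot a^2/r^4\big)$. Its fibre integral is then $\cO(a^3/\rho^2)\subset\cO(a^2)$.

The components of $\hat\nu$ that involve $dx$ carry a factor $r/\rho$. On the fibres, $\omega_i\wedge\hat\nu$ vanishes except where $r\asymp\rho$. Hence, as a form on $M_t$,
\begin{equation}\label{eq:orth}
\omega_i\wedge\hat\nu=\cO\big((r/\rho)\,a^2/r^4\big).
\end{equation}
We pair each term of \eqref{eq:E} with $\hat\nu$. The term $d\gamma$ contributes zero, by Stokes' theorem. The term $\iota_V\varphi$ is negligible, by \eqref{eq:orth} and because $\varphi-\varphi^\pr=\cO(r/\rho)$. By \eqref{eq:factors}, the term $\pt_t(\Sigma_f+\sigma)$ contributes $-c_0\pt_tf$, up to negligible terms.

It remains to compute $\ob(\tau)$. Let $\pi_*$ denote integration over the fibres. By \eqref{eq:orth} again, $\pi_*(\hat\nu\wedge\tau\wedge\varphi)=\ob(\tau)\,dx^{123}+\cO(a^3/\rho^2)$. On the other hand, \eqref{eq:basic} gives
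\[
\pi_*(\hat\nu\wedge\tau\wedge\varphi)=\pi_*(\hat\nu\wedge d\psi)=d\,\pi_*(\hat\nu\wedge\psi).
\]
The form $\psi$ differs from the expression in \eqref{eq:product} by $\cO(rw)$. The component of $\hat\nu$ with two factors $dx$ vanishes outside the core. Also $\int\hat\nu\wedge\omega_i=c_0\,\pt_if$, because $\omega_i-(\pt_if)\nu_c$ is exact on the fibre. Therefore
\[
\pi_*(\hat\nu\wedge\psi)=-c_0*_3df+\cO(a^3/\rho),
\]
and so $\ob(\tau)=-c_0\sum_i\pt_i^2f+\cO(a^3/\rho^2)$. This proves the formula.

All the identities used above hold for every state. Each remainder is a product of quantities from the proof of Lemma \ref{lem:error} with components of $\hat\nu$. Differentiating any of these factors in the direction of an increment multiplies its bound by $\rho^\kappa$, which gives the last assertion.
\end{proof}

\subsection{Approximate solutions of arbitrary order}

\begin{lemma}\label{lem:step}
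Fix a state with $E=\cO(\rho^{1/4}w)$, and let $\kappa>0$ be non-integral. There is a continuous linear map which assigns to each $G=\cO(\rho^\kappa w)$ in $\Omega^2_{14}$ an increment of order $\kappa$ with
\[
DE(h,\sigma',\gamma')=G+\cO(\rho^{\kappa+1/4}w).
\]
\end{lemma}

\begin{proof}
Write $\mu=\rho^\kappa w$.

\emph{Step 1: the periods.} By Lemma \ref{lem:heat}(i), the equation $\Box h=-\ob(G)/c_0$ has a solution $h=\cO(\rho^{\kappa+1}a^2)$. The form $G'=G-DE(h,0,0)$ is $\cO(\mu)$. The derivative of $\ob(E)$ is $\ob(DE)+\int E\wedge D\hat\nu$, and $\pi_7DE=-(D\pi_7)E$. So Proposition \ref{prop:period} and the hypothesis on $E$ give
\begin{equation}\label{eq:obsmall}
\ob(G')=\cO(\rho^{\kappa-3/4}a^2),\qquad \pi_7G'=\cO(\rho^{1/4}\mu).
\end{equation}
By Lemma \ref{lem:error}(iii), it now suffices to find $\sigma'=\cO(r^2\mu)$ with $(\pt_t+\Delta_\varphi)\sigma'=G'+\cO(\rho^{1/4}\mu)$. Let $r_c=(a\rho)^{1/2}$, so that $a/r_c=r_c/\rho\leqslant\rho^{1/2}$. Split
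\[
G'=G_{\rm in}+G_{\rm out},\qquad G_{\rm in}=\vartheta(|y|/r_c)\,G' .
\]

\emph{Step 2: the inner part.} Use the coordinates $(x,z)$ on the whole tube, and regard $G_{\rm in}$ as a family of forms on $X$ with values in $\Lambda^*\R^3$. Let $\Delta_X$ be the fibrewise Hodge Laplacian. In these coordinates $\varphi$ differs from the fibrewise product by $\cO(r/\rho)$, and the two metrics are uniformly equivalent. Hence, for any weight $\mu'$,
\begin{equation}\label{eq:inner}
u=\cO(r^2\mu')\quad\Longrightarrow\quad(\pt_t+\Delta_\varphi)u=\Delta_Xu+\cO(\mu'r/\rho).
\end{equation}
We have $\ob(G_{\rm out})=\cO(\rho^{\kappa-1}a^2(a/r_c)^3)$. With \eqref{eq:obsmall}, this shows that $c_0^{-1}\ob(G_{\rm in})\nu_c$ is $\cO(\rho^{1/4}\mu)$. By Lemma \ref{lem:fibre} we can solve
\[
\Delta_Xu=G_{\rm in}-c_0^{-1}\ob(G_{\rm in})\,\nu_c .
\]
The right side is both $\cO(\mu)$ and $\cO(\mu\,(r_c/r)^{1/2})$. Applying the lemma with $p=3$ and $p=7/2$, we find that $u$ is both $\cO(r^2\mu)$ and $\cO(r^2\mu\,(r_c/r)^{1/2})$. Put $\sigma_{\rm in}=\vartheta_2u$. The error in \eqref{eq:inner}, and the error from the cut-off at $r\asymp\rho$, are $\cO(\mu\,(r_c/\rho)^{1/2})$. Thus
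\[
(\pt_t+\Delta_\varphi)\sigma_{\rm in}=G_{\rm in}+\cO(\rho^{1/4}\mu).
\]

\emph{Step 3: the outer part.} Regard $G_{\rm out}=\cO(\rho^{\kappa+3m-1}|y|^{-3})$ as a form on flat $\R^7$, invariant under $y\mapsto-y$. Lemma \ref{lem:heat}(ii), applied to its components, gives an invariant solution of $\Box u=G_{\rm out}$ with $u=\cO(\rho^{\kappa+3m-1}|y|^{-1})$. On $\{|y|<r_c\}$ the form $u$ and its $(x,t)$-derivatives are caloric. Interior estimates from $L^1$, on parabolic cylinders of radius comparable to $r_c$, then improve the bound to
\[
u=\cO(r^2\mu\cdot r/r_c)\qquad\text{for } |z|\geqslant4,\ r\leqslant r_c .
\]
Put $\sigma_{\rm out}=(1-\vartheta(|z|/4))u$. The cut-off, at $r\asymp a$, produces an error $\cO(\mu\,a/r_c)$. Outside the core $\varphi$ differs from the flat form by $\cO((a/r)^4+\rho)$. This produces an error bounded by
\[
\mu\big((a/r)^4+\rho\big)\min(1,r/r_c)\leqslant C\rho^{1/2}\mu ,
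\]
with all derivatives. So $\sigma'=\sigma_{\rm in}+\sigma_{\rm out}$ has the required property. Every step is linear and continuous in $G$.
\end{proof}

\begin{theorem}[Approximate solutions]\label{thm:approx}
For every $N$ there is a state, defined on all of $M\times[t_1,0)$, such that each $\varphi(t)$ is isotopic to $\bar\varphi$ and
\[
\cF(\varphi,V)=dE,\qquad E=\cO(\rho^{N+1}).
\]
Moreover, for every integer $N'\geqslant3m$ there is a continuous linear map $G\mapsto(\chi,W,G')$, defined on $2$-forms $G=\cO(\rho^{N'})$, such that $\chi$ is exact and
\begin{equation}\label{eq:formal}
D\cF(\chi,W)=d(G-G'),\qquad \chi,\,W=\cO(\rho^{N'-3m}),\qquad G'=\cO(\rho^N).
\end{equation}
\end{theorem}

\begin{proof}
Begin with the state $(F,0,0)$, and take $\kappa=0$ and $G'=-E$ in the preceding proof. Since $\Box F=0$, Proposition \ref{prop:period} gives \eqref{eq:obsmall}. By Lemma \ref{lem:error}(ii), $G_{\rm out}$ is already $\cO(\rho^{1/2}w)$. So Step 2 alone gives an increment of order $0$, with $h=0$, such that $DE=-E+\cO(\rho^{1/4}w)$. By Taylor's formula and Lemma \ref{lem:error}(i), adding it produces a state with error $\cO(\rho^{1/4}w)$.

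Suppose that a state has error $\cO(\rho^\kappa w)$, where $\kappa\geqslant1/4$ is non-integral. Add the increment that Lemma \ref{lem:step} assigns to $-E$. By Lemma \ref{lem:error}(i), the new error is $\cO(\rho^{\kappa+1/4}w)+\cO(\rho^{2\kappa}w)=\cO(\rho^{\kappa+1/4}w)$. Whenever $\kappa$ is an integer we first lower it by $1/8$. After finitely many steps, $E=\cO(\rho^{N+1})$ near the origin.

Now multiply $f-F$, $\sigma$ and $\gamma$ by $\vartheta(\rho/\rho_*)$. The resulting form $\varphi$ is defined globally, and it differs from $\varphi_F$ by an exact form of size $O(\rho_*^{1/4})$. For small $\rho_*$ it is therefore isotopic to $\bar\varphi$, by Proposition \ref{prop:isotopy}. Away from the origin, the condition $E=\cO(\rho^{N+1})$ only says that $E$ has bounded derivatives.

For the second assertion, differentiate $\cF(\varphi,V)=dE$. Every increment gives an exact form $\chi=D\varphi$ and a vector field $W=DV$ with $D\cF(\chi,W)=d(DE)$. The $\Lambda^2_7$-part of $G$ is absorbed in $W$, because $D\cF(0,W)=-d(\iota_W\varphi)$. By \eqref{eq:weights}, $G=\cO(\rho^\kappa w)$ with $\kappa=N'-3m+7/2$. Apply Lemma \ref{lem:step} to $\pi_{14}G$, and repeat the procedure on the successive remainders finitely many times. Cutting the increments off away from the origin only affects $G'$ where $\rho\asymp1$.
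\end{proof}

\subsection{Solvability of the linearised equation}

Fix a large integer $N$ and a state as in Theorem \ref{thm:approx}. The exponents $n_0$ and $n$ below depend only on $m$, and in particular not on $N$. By Lemma \ref{lem:Dtau},
\begin{equation}\label{eq:L}
D\cF\big(d\sigma,W(d\sigma)\big)=d(L\sigma),\qquad L\sigma:=\pt_t\sigma+d^*d\sigma+\mathcal A\,d\sigma .
\end{equation}
The bundle map $\mathcal A$ is linear in $\tau$ and $V$, so $\mathcal A=\cO(\rho^{-1})$. The metric satisfies $|\pt_tg|\leqslant C\rho^{-2}$.

We write $\|\cdot\|$ for the $L^2$-norm on space-time, and $\equiv$ for equality modulo spatially exact forms. Let $\cY$ be the Banach space of distributional $2$-forms $G=G_0+d^*G_1$, normed by the infimum of $\|\rho^{1-N}G_0\|+\|\rho^{-N}G_1\|$ over all such decompositions.

The difficulty is that a solution must vanish to high order at the origin, and a solution of the initial value problem has no reason to do so. We first solve a damped equation. The following lemma shows that the damping term can be traded for an error to which Theorem \ref{thm:approx} applies.

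\begin{lemma}[Smoothing]\label{lem:smooth}
There is an integer $n_0$ with the following property. For every $\delta\in(0,1)$, each $2$-form $B$ with $[B]:=\|\rho^{1-N}B\|+\|\rho^{2-N}dB\|<\infty$ has a decomposition
\[
B\equiv B_0+\pt_tB_1+B_2 ,
\]
linear in $B$, such that $B\mapsto B_0$ is continuous into $\cO(\rho^{N-n_0})$ and
\[
\|\rho^{-N}dB_1\|+\|\rho^{1-N}B_2\|\leqslant C\delta[B],
\]
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
Cover space-time, with bounded overlap, by cells of spatial size comparable to $\rho$ and duration comparable to $\rho^2$. We use two kinds of cell. Those near the cores are products, in the coordinates $(x,z,t)$, of a ball in $\R^3$, a large compact domain in $X$ and an interval. The others are coordinate cylinders on which $r\asymp\rho$. There is a subordinate partition of unity by functions that are $\cO(1)$ and have gradient at most $C/\rho$. So we may assume that $B$ is supported in one cell, and rescale so that $\rho\asymp1$.

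On the cell, the metric is uniformly equivalent to a fixed complete metric $g_0$. This is the product of $\R^3$ with a rescaled copy of $X$ in the first case, and Euclidean $\R^7$ in the second. Using $g_0$, put
\[
S=e^{-\delta^2\Delta},\qquad H=d^*\!\int_0^{\delta^2}e^{-s\Delta}\,ds .
\]
Then $S$ commutes with $d$, we have $1-S=dH+Hd$, and the spectral theorem gives $\|H\|\leqslant\delta$.

Let $\pt_t'$ be the coordinate time derivative of the cell. Extend $B$ by zero, and let $J$ be convolution in time with a standard mollifier supported in $[0,\delta]$. Then $1-J=\pt_t'J_1$, where $J_1$ is a convolution of norm at most $\delta$. We obtain
\[
B=JSB+\pt_t'J_1SB+dHB+H\,dB .
\]
Multiply by a cut-off function $e$ for the cell, equal to $1$ on the support of $B$, and set $B_0=eJSB$ and $B_1=eJ_1SB$. The spatial vector field $\xi=\pt_t'-\pt_t$ is bounded, and $\pt_t'B_1\equiv\pt_tB_1+\iota_\xi dB_1$. So the decomposition holds with
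\[
B_2=eH\,dB-de\wedge HB-(\pt_t'e)J_1SB+\iota_\xi dB_1 ,
\]
and the $L^2$ bounds follow.

Finally, $\Delta$ commutes with $\pt_x$ and $\pt_t'$. So each of the forms $(\pt_t')^i\pt_x^j\Delta^lJSB$ is bounded in $L^2$, on every time slice, by $C_{\delta,i,j,l}\|B\|$. Elliptic estimates on balls of radius comparable to $r$ give $JSB=\cO(r^{-7/2})$. Undoing the rescaling, and using $r\geqslant\rho^m$, we lose a power of $\rho$ that depends only on $m$.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $N\geqslant n_0+3m$. There are $t_2\in(t_1,0)$ and a continuous linear map $G\mapsto(\chi,W_1)$ on $\cY$, where $\chi$ is exact,
\[
\rho^{\,n_0+3m-N}\chi\in L^2,\qquad W_1=\cO(\rho^{N-n_0-4m}),
\]
such that $D\cF\big(\chi,W(\chi)+W_1\big)=dG$ for $t>t_2$.
\end{proposition}

\begin{proof}
Given $G\in\cY$, let $\sigma$ be the weak solution of the linear parabolic problem
\[
\pt_t\sigma+\Delta_\varphi\sigma+\mathcal A\,d\sigma+K\rho^{-2}\sigma=G,\qquad \sigma(t_1)=0 .
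\]
It exists on every interval $[t_1,t']$ with $t'<0$. Pair the equation with $\rho^{-2N}\sigma$. The terms coming from $\mathcal A$, $\nabla\rho$, $\pt_t\rho$ and $\pt_tg$ are bounded pointwise by
\[
C\rho^{-2N}\big(\rho^{-1}|\sigma|(|d\sigma|+|d^*\sigma|)+\rho^{-2}|\sigma|^2\big).
\]
For a large constant $K$ they are absorbed, and we get
\[
\|\rho^{-N}d\sigma\|+\|\rho^{-N-1}\sigma\|\leqslant C\|G\|_{\cY}.
\]
Thus $L\sigma\equiv G-B$, where $B=K\rho^{-2}\sigma$ satisfies $[B]\leqslant C\|G\|_{\cY}$. Lemma \ref{lem:smooth} gives
\[
L(\sigma+B_1)\equiv G-B_0-\mathcal TG,\qquad \mathcal TG:=B_2-(d^*+\mathcal A)\,dB_1 .
\]
The operator $\mathcal T$ has norm at most $C\delta$ on $\cY$. Fix $\delta$ so that this is at most $1/2$, and apply the construction to $(1-\mathcal T)^{-1}G$. We obtain $\sigma_1$ with $\rho^{-N}d\sigma_1\in L^2$ and
\[
L\sigma_1\equiv G-G^\circ,\qquad G^\circ=\cO(\rho^{N-n_0}).
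\]

Apply \eqref{eq:formal} to $G^\circ$, and call the resulting pair $(\chi^\circ,W^\circ)$. Put $\chi=d\sigma_1+\chi^\circ$ and $W_1=W^\circ-W(\chi^\circ)$. By \eqref{eq:L},
\[
D\cF\big(\chi,W(\chi)+W_1\big)=d(G-\mathcal SG),
\]
where $\mathcal S\colon\cY\to\cO(\rho^N)$ is linear and continuous. In particular $|\mathcal SG|\leqslant C\rho^N\|G\|_{\cY}$. Hence the operator $1_{\{t>t_2\}}\mathcal S$ has norm at most $C|t_2|^{1/2}\leqslant1/2$ on $\cY$ when $t_2$ is close to $0$. Precomposing with $(1-1_{\{t>t_2\}}\mathcal S)^{-1}$ finishes the proof.
\end{proof}

\subsection{Finite-time singularity}

\begin{theorem}\label{thm:main}
Let $(M,\bar\varphi)$ be a compact $7$-manifold with a closed $\Gt$-structure, let $U\subset M$ be nonempty and open, and let $m\geqslant2$. There is a closed $\Gt$-structure isotopic to $\bar\varphi$ whose Laplacian flow has the properties stated in Theorem \ref{thmA}. Its maximal time $T$, and its $C^1$-distance from $\bar\varphi$ on $M\setminus U$, can be made arbitrarily small.
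\end{theorem}

\begin{proof}
Carry out the constructions of Section \ref{sec:geom} inside $U$. To each point with $t\geqslant t_2/2$ attach the backward parabolic cylinder of radius $cr$, where $c>0$ is a small constant. Let $|u|_j$ denote the sum, over $i\leqslant j$, of the averaged $L^{10}$-norms of $r^i\nabla^iu$ on this cylinder. For $j=2$ we also include $r^2\pt_tu$. Since $10>7+2$, the quantity $|u|_2$ controls the scale-invariant H\"older norms of $u$ and $r\nabla u$. For $2$-forms $G$ supported in $\{t\geqslant t_2/2\}$ put
\[
\|G\|_*:=\sup\rho^{-N}|G|_1 .
\]
Then $\|G\|_{\cY}\leqslant C\|G\|_*$.

Let $(\chi,W_1)$ be assigned to $G$ by Proposition \ref{prop:linear}. As $\chi$ is closed, it solves
\begin{equation}\label{eq:parab}
\pt_t\chi+\Delta_\varphi\chi+d(\mathcal A\chi)=d(G+\iota_{W_1}\varphi)\qquad\text{for } t>t_2 .
\end{equation}
At scale $r$ this system is uniformly parabolic, with uniformly smooth coefficients. Interior $L^p$ estimates and the bound $r\geqslant\rho^m$ give an integer $n\geqslant n_0+4m$, depending only on $m$, such that
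\begin{equation}\label{eq:loss}
|\chi|_2+|W_1|_2\leqslant C\rho^{N-n}\|G\|_* .
\end{equation}
We now fix $N=2n+m$.

With $W=W(\chi)+W_1$, we have
\begin{gather*}
\cF(\varphi+\chi,V+W)=d\big(E+G-\cQ(G)\big),\\
\cQ(G):=\tau(\varphi+\chi)-\tau(\varphi)-D\tau(\chi)+\iota_W\chi .
\end{gather*}
The form $\cQ(G)$ is at least quadratic in $(\chi,W_1)$ and affine in $\nabla\chi$. By \eqref{eq:loss} and the choice of $N$, for $G$ and $\tilde G$ in a small ball,
\[
\rho^{-N}|\cQ(G)-\cQ(\tilde G)|_1\leqslant C\big(\|G\|_*+\|\tilde G\|_*\big)\|G-\tilde G\|_* .
\]
Moreover $\|1_{\{t>t_0\}}E\|_*\to0$ as $t_0\to0$. Indeed, $\rho^{-N}|E|_1\leqslant C\rho$ is small near the origin, while elsewhere the set $\{t>t_0\}$ occupies a small fraction of each cylinder. The constants above do not depend on $t_0$. So, for $t_0$ close to $0$, the map
\[
G\longmapsto1_{\{t>t_0\}}\big(\cQ(G)-E\big)
\]
is a contraction of a small ball, and its fixed point tends to zero as $t_0\to0$.

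For this fixed point, $\tilde\varphi=\varphi+\chi$ is positive and $\cF(\tilde\varphi,V+W)=0$ on $(t_0,0)$. The field $W_1$ is smooth and $\chi$ is small. Hence \eqref{eq:parab}, with $G=\cQ(G)-E$, is a strictly parabolic quasilinear system for $\chi$ with smooth coefficients. By Schauder theory, $\chi$ is smooth on $(t_0,0)$, and $|r^j\nabla^j\chi|\leqslant C_j\rho$ for all $j$ when $t\geqslant t_0/2$.

Pulling back by the flow of $-(V+W)$ gives the Laplacian flow on $[t_0/2,0)$ with initial value $\tilde\varphi(t_0/2)$. This initial value is joined linearly to $\varphi(t_0/2)$ through cohomologous closed $\Gt$-structures, so it is isotopic to $\bar\varphi$. On $M\setminus U$ it equals $\bar\varphi+\chi$, and $\chi\to0$ there in $C^1$ as $t_0\to0$.

It remains to read off the geometry. The volume is bounded by construction. Lemma \ref{lem:error} and \eqref{eq:loss} give $|\tau(\tilde\varphi)|^2\leqslant C\rho^{-2}\leqslant C|t|^{-1}$. Bounded geometry at scale $r$ gives $|\Rm|\leqslant Cr^{-2}\leqslant C|t|^{-m}$.

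Now take a point on the $2$-sphere over $x=0$, where $|q|$ is a constant multiple of $|t|^{m/2}$, and divide lengths by $|q|$. As $t\to0$, the difference $\tilde\varphi-\varphi^\pr$ tends to zero with all derivatives on bounded sets. Also $\zeta\to e_1$, and the dependence of $\varphi^\pr$ on $x$ disappears because $|q|/\rho\to0$. The rescaled structures therefore converge smoothly to $\R^3\times X$. This limit is not flat, so $\sup_M|\Rm|\geqslant C^{-1}|t|^{-m}$, and the flow cannot be continued to $t=0$.
\end{proof}

\appendix
\section{The heat equation with prescribed vanishing order}

The next lemma uses the familiar device of subtracting Taylor polynomials from heat potentials; cf.\ \cite{Han}. Here $\rho$ is the parabolic distance to the origin, and $\cO$ refers to the derivatives $\rho\,\pt_x$, $\rho^2\pt_t$ and $|y|\pt_y$.

\begin{lemma}\label{lem:heat}
Let $N>0$ be non-integral. Near the origin, and for $t<0$, the equation $\Box u=G$ has a continuous linear solution operator in each of the following cases:
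\begin{itemize}
\item[(i)] on $\R^3$, from $G=\cO(\rho^{N-2})$ to $u=\cO(\rho^N)$;
\item[(ii)] on $\R^3\times\R^4$, in the sense of distributions, from $G=\cO(\rho^{N+1}|y|^{-3})$ to $u=\cO(\rho^{N+1}|y|^{-1})$.
\end{itemize}
In case (ii) the operator commutes with $y\mapsto-y$.
\end{lemma}

\begin{proof}
First let $G$ be supported where $\rho\asymp1$, and let $u$ be its forward heat potential. In case (i), $u$ is bounded with all derivatives. In case (ii), integrating the heat kernel over $x$ and $t$ gives
\[
|u|\leqslant C\int_{\R^4}|y-y'|^{-2}|y'|^{-3}\,dy'=C|y|^{-1}.
\]
The same bound holds for derivatives in $(x,t)$, and elliptic estimates on annuli in $\R^4$ then control the derivatives $|y|\pt_y$. In both cases $u$ is smooth and caloric near the origin, and it decays rapidly with all derivatives as $\rho\to\infty$.

In general, write $G=\sum_{j\geqslant0}G_j$, with $G_j$ supported where $\rho\asymp2^{-j}$. Let $u_j$ be the potential of $G_j$, and let $P_j$ be its Taylor polynomial at the origin of parabolic degree $k=\lfloor N\rfloor$. Each $P_j$ is caloric. By scaling, $u_j-P_j$ satisfies the required bound where $2^j\rho\asymp1$. It is $\cO(2^{-jN}(2^j\rho)^{k+1})$ where $2^j\rho$ is small, and $\cO(2^{-jN}(2^j\rho)^k)$ where $2^j\rho$ is large. Since $k<N<k+1$, the series $u=\sum_j(u_j-P_j)$ converges and has the stated bounds.
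\end{proof}

\end{document}
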